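\documentclass[a4paper,10pt]{article}
\usepackage[a4paper, total={6in, 8in}]{geometry}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{lemma}[Def]{Lemma}
\newtheorem{cor}[Def]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[Def]{Remark}
\newtheorem{ex}[Def]{Example}

\DeclareMathOperator{\Hh}{H}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\dv}{div}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}

\title{Non-Injectivity of the Descent Map on $R$-Equivalence Classes for Rational Surfaces over Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

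\begin{document}

\maketitle

\begin{abstract}
Let $k$ be a field of characteristic zero, let $X$ be a smooth, projective, geometrically rational $k$-surface with a rational point, and let $S$ be its N\'eron--Severi torus. The descent theory of Colliot-Th\'el\`ene and Sansuc provides a map $X(k)/R\to \Hh^1(k,S)$, which is known to be injective for conic bundles with at most four degenerate fibres. Over number fields and $p$-adic fields, its analogue for zero-cycles is injective for every $X$. We prove that injectivity on $R$-equivalence classes fails over every number field, and over every $p$-adic field with $p$ odd. The first example is an explicit del Pezzo surface of degree $2$. Two further constructions show that the fibres of the map can be arbitrarily large, and that over a $p$-adic field $R$-equivalence can be non-trivial even if $\Hh^1(k,S)=0$.
\end{abstract}

\section*{Introduction}

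Let $k$ be a field of characteristic zero, and let $X$ be a smooth, projective, geometrically rational $k$-surface. Following Manin \cite[Section 14]{Manin}, we call $R$-equivalence the finest equivalence relation on $X(k)$ such that every $k$-morphism $\PP^1_k\to X$ sends $\PP^1(k)$ into a single class. The main tool for separating these classes is due to Colliot-Th\'el\`ene and Sansuc \cite{descente}. Let $S$ be the torus with character module $\Pic(\overline X)$, fix a point $P\in X(k)$, and let $Y\to X$ be the universal $S$-torsor whose fibre over $P$ is trivial. Taking the fibre of $Y$ over a point defines a map
$$\ev\colon X(k)/R\longrightarrow \Hh^1(k,S).$$
By \cite[Proposition 12]{tores}, it is the composition of $Q\mapsto [Q-P]$ with a homomorphism
$$\Phi\colon A_0(X)\longrightarrow \Hh^1(k,S),$$
where $A_0(X)$ is the Chow group of zero-cycles of degree zero. The basic question is whether $\ev$ is injective, that is, whether universal torsors compute $R$-equivalence. This would be the case if universal torsors with a rational point were always stably rational, a property that Colliot-Th\'el\`ene and Sansuc asked about.

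For zero-cycles the answer is positive over the fields of arithmetic interest. After the work of Bloch \cite{Bloch} and of Colliot-Th\'el\`ene and Sansuc \cite{sequel} on conic bundles, Colliot-Th\'el\`ene \cite{H90} proved that $\Phi$ is injective for every $X$ when $k$ is a number field or a $p$-adic field.

For rational points, the injectivity of $\ev$ was established for Ch\^atelet surfaces by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CTSSD}, and then for all conic bundles with four degenerate geometric fibres by Colliot-Th\'el\`ene and Skorobogatov \cite{CTSk}. Over a $p$-adic field, Koll\'ar \cite{Kollar} showed that $X(k)/R$ is finite, and Koll\'ar and Szab\'o \cite{KSz} showed that it is trivial if $X$ has good reduction and the residue field is large enough.

Recently, the question on stable rationality received a negative answer in \cite{irr}, already over $\QQ$. Over $\QQ(s)$ and $\QQ_7(s)$, that paper also exhibits two points of a universal torsor over a del Pezzo surface of degree $2$ which are not rationally equivalent on a compactification of the torsor. These two points lie above the same point of the surface, and the injectivity question over number fields is left open there.

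In this paper we answer it in the negative. We work with a $p$-adic field $K$, where $p$ is odd, and a dense subfield $k\subset K$. Thus $k$ may be $K$ itself, or an arbitrary number field, with $K$ its completion at a finite place not dividing $2$.

Section \ref{secdp} contains the first example.

\begin{thmintro}
\label{thm1}
Let $K$ be a $p$-adic field with $p\neq 2$, and let $k$ be a dense subfield of $K$. There exist a del Pezzo surface $X$ of degree $2$ over $k$ and two points $P,Q\in X(k)$ such that:
\begin{itemize}
\item the zero-cycle $P-Q$ is rationally equivalent to zero over $k$,
\item the points $P$ and $Q$ are not $R$-equivalent, even over $K$.
\end{itemize}
In particular, the map $\ev\colon X(k)/R\to \Hh^1(k,S)$ is not injective.
\end{thmintro}

For $k=\QQ$ and $K=\QQ_3$, one can take the surface of bidegree $(2,2)$ in $\PP^1\times \PP^2$ given by
\begin{equation}
\label{explicit}
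(t^2-5t+1)(x^2+y^2)+3y(2x-y)=3(3t-1)(t-3)z^2,
\end{equation}
together with the points $(x:y:z)=(3:0:1)$ of the fibres $t=0$ and $t=\infty$. It is a conic bundle with six degenerate geometric fibres.

In Section \ref{seccb} we allow more degenerate fibres, and we show that the failure of injectivity is not bounded.

\begin{thmintro}
\label{thm2}
Let $k\subset K$ be as in Theorem \ref{thm1}, and let $m\geq 2$. There exist a conic bundle surface $X\to\PP^1_k$ and $m$ points of $X(k)$ that are pairwise rationally equivalent over $k$, no two of which are $R$-equivalent over $K$.
\end{thmintro}

One might still hope that $R$-equivalence is trivial whenever the target of $\ev$ vanishes. The last example rules this out as well.

\begin{thmintro}
\label{thm3}
Let $K$ be a $p$-adic field with $p\neq 2$. There exists a conic bundle surface $X\to\PP^1_K$, with eight degenerate geometric fibres, such that:
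\begin{itemize}
\item the groups $\Br(X)/\Br(K)$, $\Hh^1(K,S)$ and $A_0(X)$ are trivial,
\item the set $X(K)/R$ has at least two elements.
\end{itemize}
\end{thmintro}

The three theorems rest on the same obstruction. We place a degenerate fibre over a point $\theta$ that is $p$-adically close to a point $\tau$ of smaller degree, in such a way that every element of $K(\tau)$ is a square in $K(\theta)$. Universal torsors cannot detect this fibre at rational points far from $\theta$. A rational curve that dominates the base, however, has to meet the fibre. A Galois-theoretic argument then shows that the curve obeys the same parity constraint as if the fibre over $\tau$ were degenerate too (Proposition \ref{parity}).

The argument uses that $p$ is odd, and we do not know whether $\ev$ is injective over $2$-adic fields. Since the obstruction is local, it does not decide whether $X(k)/R$ is finite for a number field $k$.

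\subsection*{Notations}

All fields have characteristic zero, except for the residue fields of $p$-adic fields. The letter $K$ always denotes a finite extension of $\QQ_p$ with $p$ odd, and $\FF_q$ is its residue field. We fix an algebraic closure $\overline K$, with valuation $v$ normalised by $v(K^*)=\ZZ$ and with maximal ideal $\mathfrak m$.

Let $K\subset E\subset \overline K$ be a finite extension. We write $\Gamma_E$ for its absolute Galois group and $v_E$ for the multiple of $v$ with $v_E(E^*)=\ZZ$. The residue degree of a finite extension $E'/E$ is $f(E'/E)$. The unramified extension of $E$ of degree $n$ is $E_n$, and $E^\sharp$ is the composite of all quadratic extensions of $E$. Since $p$ is odd, $E^\sharp=E_2(\sqrt{\pi_E})$ for any uniformiser $\pi_E$ of $E$.

For $x,y\in\overline K^*$ we write $x\approx y$ if $x/y\in 1+\mathfrak m$. If moreover $x,y\in E$, then $x/y$ is a square in $E$ by Hensel's Lemma.

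\section{Preliminary results}

In this section we establish two criteria. The first one produces rational equivalences on a conic bundle over any field. The second one restricts the rational curves on a conic bundle over $K$.

\subsection{A criterion for rational equivalence}

In this subsection $k$ is an arbitrary field. We begin with some standard facts on residues and conic bundles, for which we refer to \cite[Chapters 6 and 7]{GS} and \cite[Section 11.3]{Brauer}.

Let $\alpha\in\Br(k(t))$ be a class killed by $2$. For $\theta\in\PP^1(\overline k)$, we denote by $\partial_\theta(\alpha)\in k(\theta)^*/k(\theta)^{*2}$ its residue at the corresponding closed point. If the residue is trivial, then $\alpha$ has a value $\alpha(\theta)\in\Br(k(\theta))$. If all the residues are trivial, then $\alpha$ comes from $\Br(k)$. For a quaternion class $\alpha=(F,h)$ with $F,h\in k[t]$, the following rules hold:
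\begin{itemize}
\item the residue is trivial at the points of $\mathbb A^1$ where $Fh$ does not vanish;
\item it is trivial at $\infty$ if $F$ and $h$ have even degree;
\item at a simple root $\theta$ of $F$ with $h(\theta)\neq 0$ it is the class of $h(\theta)$, and symmetrically.
\end{itemize}
Let $\phi\in k(w)$ be a non-constant function, viewed as a morphism $\PP^1_k\to\PP^1_k$. If $\phi$ has ramification index $e$ at $r\in\PP^1(\overline k)$, then
\begin{equation}
\label{pullback}
\partial_r(\phi^*\alpha)=\partial_{\phi(r)}(\alpha)^e\quad\text{in } k(r)^*/k(r)^{*2}.
\end{equation}

By a conic bundle we mean a smooth projective surface $X$ with a morphism $g\colon X\to\PP^1_k$ whose fibres are geometrically reduced plane conics. Its class is the quaternion class $\alpha\in\Br(k(t))$ of the generic fibre. Every quaternion class $\alpha$ is the class of a conic bundle with the following property: the fibre over $\theta$ is the smooth conic of class $\alpha(\theta)$ if $\partial_\theta(\alpha)$ is trivial, and otherwise it is a pair of lines, conjugate over the quadratic extension defined by $\partial_\theta(\alpha)$. We call it a standard conic bundle.

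Rational curves on $X$ correspond to changes of variable that kill $\alpha$. This point of view is classical, and it was used by Yanchevski\u{\i} \cite{Yan} and Mestre \cite{Mestre} to construct such curves. We use it to exclude them.

\begin{Def}
A function $\phi\in k(w)$ splits $\alpha$ if it is non-constant and $\phi^*\alpha=0$. A subset $U\subset \PP^1(k)$ is $\alpha$-saturated if, for every $\phi$ that splits $\alpha$, the set $\phi(\PP^1(k))$ is either contained in $U$ or disjoint from $U$.
\end{Def}

\begin{lemma}
\label{saturated}
Let $g\colon X\to\PP^1_k$ be a conic bundle of class $\alpha$, and let $U$ be $\alpha$-saturated. If $P,Q\in X(k)$ satisfy $g(P)\in U$ and $g(Q)\notin U$, then $P$ and $Q$ are not $R$-equivalent.
\end{lemma}

\begin{proof}
Let $j\colon\PP^1_k\to X$ be a morphism, and put $\phi=g\circ j$. If $\phi$ is not constant, then $j$ defines a $k(w)$-point of the generic fibre, so $\phi$ splits $\alpha$. Hence, in every case, $j(\PP^1(k))$ is contained in $g^{-1}(U)$ or disjoint from it.
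\end{proof}

The next statement is the elementary part of the description of $A_0(X)$ given in \cite{Bloch} and \cite{sequel}. We include the proof.

\begin{prop}
\label{rateq}
Let $g\colon X\to\PP^1_k$ be a conic bundle of class $(F,h)$, where $h$ is not a square in $k(t)$, and let $P,Q\in X(k)$. Suppose that there is a function $\psi\in k(t)^*$ such that:
\begin{itemize}
\item the divisor of $\psi$ is $g(P)-g(Q)$,
\item the class $(\psi,h)\in\Br(k(t))$ is trivial.
\end{itemize}
Then $P-Q$ is rationally equivalent to zero.
\end{prop}

\begin{proof}
Let $C$ be the smooth projective curve with function field $k(t)(\sqrt h)$. The generic fibre of $g$ has a point over $k(C)$, so there is a morphism $j\colon C\to X$ over $\PP^1_k$. By the second condition, $\psi$ is the norm of some $u\in k(C)^*$. The zero-cycle $Z=j_*\dv(u)-P+Q$ satisfies $g_*Z=0$. Therefore $Z$ is a sum of zero-cycles of degree zero, each supported on one fibre.

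Such cycles are rationally equivalent to zero. This is clear on a smooth conic, where a divisor of degree zero is principal. On a singular conic, the components of the normalisation are projective lines over a finite extension of the base field. Hence every closed point is rationally equivalent to a multiple of the singular point, and the claim follows. Since $j_*\dv(u)$ is also rationally equivalent to zero, so is $P-Q$.
\end{proof}

\subsection{A parity criterion for rational curves}

We now work over the $p$-adic field $K$. After three lemmas, we prove the constraint on splitting functions from which all our examples derive.

We call disc an element $\xi$ of the group $\overline K^*/(1+\mathfrak m)$, viewed as a subset of $\overline K^*$. All the elements of $\xi$ have the same valuation, denoted by $v(\xi)$. The group $\Gamma_K$ acts on the set of discs with open stabilisers.

For $\rho\in\QQ$, let $v_\rho$ be the Gauss valuation on $\overline K(w)$, defined on polynomials by
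$$v_\rho\Bigl(\sum_i a_iw^i\Bigr)=\min_i\bigl(v(a_i)+i\rho\bigr).$$
It is invariant under the action of $\Gamma_K$ on the coefficients. For a fixed $\psi\in\overline K(w)^*$, the function $\rho\mapsto v_\rho(\psi)$ is continuous. Furthermore, if $v(r)=\rho$ and no zero or pole of $\psi$ has valuation $\rho$, then $v_\rho(\psi)=v(\psi(r))$. Both facts follow from the formula $v_\rho(w-s)=\min(\rho,v(s))$.

\begin{lemma}
\label{roots}
Let $M,M'\in\overline K[w]$ be non-zero polynomials such that $v_\rho(M-M')>v_\rho(M)$ for all $\rho\in\QQ$. Then every disc contains the same number of roots of $M$ and of $M'$, counted with multiplicity.
\end{lemma}

\begin{proof}
Let $\xi$ be a disc, let $r\in\xi$, and put $\rho=v(r)$. Choose $\gamma\in\overline K^*$ with $v(\gamma)=v_\rho(M)$. The polynomials $\gamma^{-1}M(rw)$ and $\gamma^{-1}M'(rw)$ have integral coefficients and the same non-zero reduction modulo $\mathfrak m$. By factoring them into linear polynomials, we see that the multiplicity of $1$ as a root of this reduction is the number of roots in $\xi$ of $M$, and also of $M'$.
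\end{proof}

\begin{lemma}
\label{fixed}
Let $E$ be a finite extension of $K$, and let $\xi$ be a disc fixed by $\Gamma_E$. Then $v_E(\xi)$ belongs to the ring $\ZZ_{(2)}$ of rational numbers with odd denominator.
\end{lemma}

\begin{proof}
Suppose that the denominator is even. After multiplying a power of $\xi$ by a power of a uniformiser $\pi_E$, we obtain a fixed disc $\xi'$ with $v_E(\xi')=1/2$. It contains an element $u\sqrt{\pi_E}$ with $v(u)=0$. Some element $\sigma$ of the inertia subgroup of $\Gamma_E$ sends $\sqrt{\pi_E}$ to $-\sqrt{\pi_E}$. Since $\sigma(u)\approx u$, we get $\sigma(\xi')=-\xi'$. This is different from $\xi'$ because $p$ is odd, a contradiction.
\end{proof}

\begin{lemma}
\label{frattini}
Let $L\subset E$ be finite extensions of $K$. If a non-square unit of $L^\sharp$ becomes a square in the composite field $EL^\sharp$, then $f(E/L)$ is even.
\end{lemma}

\begin{proof}
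The square root of such a unit generates over $L^\sharp$ the field $L_4(\sqrt{\pi_L})$. This field is Galois over $L$ with group $\Delta=\ZZ/4\ZZ\times\ZZ/2\ZZ$. The subfield $L^\sharp$ corresponds to the subgroup $2\Delta$, and $L_2$ corresponds to the $2$-torsion subgroup of $\Delta$. Let $\Lambda$ be the image of $\Gamma_E$ in $\Delta$. The image of $\Gamma_{EL^\sharp}$ is $\Lambda\cap 2\Delta$, which is zero by hypothesis. It follows that $2\Lambda=0$, so $\Lambda$ fixes $L_2$. In other words, $L_2\subset E$.
\end{proof}

Given a non-constant $\phi\in K(w)$, we write
$$\phi=\frac AB,\qquad A=\sum_{i=0}^nA_iw^i,\qquad B=\sum_{i=0}^nB_iw^i,$$
where $A,B\in K[w]$ are coprime and $n=\max(\deg A,\deg B)$. Thus $\phi(0)=(A_0:B_0)$ and $\phi(\infty)=(A_n:B_n)$. We keep this notation in the rest of the paper.

\begin{prop}
\label{parity}
Let $\alpha\in\Br(K(t))$ be a quaternion class, let $L$ be a finite extension of $K$, and let $\tau\in L$ and $\theta\in\overline K$. Suppose that:
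\begin{itemize}
\item the field $K(\theta)$ is $L^\sharp$,
\item the residue $\partial_\theta(\alpha)$ is the class of a non-square unit.
\end{itemize}
Let $\phi$ be a function that splits $\alpha$, such that $\phi(0)\neq\tau$, $\phi(\infty)\neq\tau$ and
\begin{equation}
\label{away}
v_\rho(\phi-\tau)<v(\theta-\tau)\quad\text{for all }\rho\in\QQ.
\end{equation}
Then
$$v_L(A_0-\tau B_0)\equiv v_L(A_n-\tau B_n)\pmod 2.$$
\end{prop}

\begin{proof}
The polynomial $A-\tau B\in L[w]$ has degree $n$ and non-zero constant term. Let $\mu(\xi)$ be the number of its roots in the disc $\xi$, counted with multiplicity. Then
\begin{equation}
\label{sum}
v_L(A_0-\tau B_0)-v_L(A_n-\tau B_n)=\sum_\xi\mu(\xi)v_L(\xi).
\end{equation}
The function $\mu$ is invariant under $\Gamma_L$, so we can group the terms into orbits. Fix a disc $\xi$, and let $E$ be the fixed field of its stabiliser in $\Gamma_L$. The contribution of the orbit of $\xi$ is
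$$\mu(\xi)\,[E:L]\,v_L(\xi)=\mu(\xi)\,f(E/L)\,v_E(\xi).$$
By Lemma \ref{fixed}, the last factor lies in $\ZZ_{(2)}$. Since \eqref{sum} is an integer, it is enough to prove that $f(E/L)$ is even whenever $\mu(\xi)$ is odd.

Assume that $\mu(\xi)$ is odd. Condition \eqref{away} can be rewritten as
$$v_\rho\bigl((\theta-\tau)B\bigr)>v_\rho(A-\tau B)\quad\text{for all }\rho\in\QQ.$$
By Lemma \ref{roots}, the polynomial $A-\theta B\in L^\sharp[w]$ has exactly $\mu(\xi)$ roots in $\xi$. The group $\Gamma_{EL^\sharp}$ fixes both this polynomial and $\xi$, so it permutes these roots and preserves their multiplicities. Consequently, there is a root $r$ of odd multiplicity and of odd degree over $EL^\sharp$.

Since $A$ and $B$ are coprime, we have $\phi(r)=\theta$, and the multiplicity of $r$ is the ramification index of $\phi$ at $r$. As $\phi^*\alpha=0$, formula \eqref{pullback} shows that $\partial_\theta(\alpha)$ becomes a square in $K(r)$. It is then a square in $EL^\sharp(r)$, and hence in $EL^\sharp$, because this extension has odd degree. Lemma \ref{frattini} now implies that $f(E/L)$ is even.
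\end{proof}

\begin{rem}
If $\alpha$ had a non-square unit as residue at $\tau$, with $L=K(\tau)$, the same congruence would follow at once from \eqref{pullback}. The point of Proposition \ref{parity} is that $\alpha$ may have trivial residue at $\tau$, in which case the congruence need not come from a class in the Brauer group of the surface.
\end{rem}

\section{Construction of the del Pezzo surface}
\label{secdp}

The goal of this section is Theorem \ref{thm1}. In Subsection \ref{subeq} we define the surface and the two points, and we check that the points are rationally equivalent. In Subsection \ref{subres} we compute the residues over $K$, and in Subsection \ref{subconc} we apply Proposition \ref{parity} with $L=K$.

From now on $k$ is a dense subfield of $K$, and $\pi\in k$ is a uniformiser of $K$. We first choose two constants.

\begin{lemma}
\label{constants}
There exist $b,c\in k$ such that $c$ is a non-square unit of $K$ and each root $\eta$ of the polynomial $cT^2+bT+1$ has the following properties:
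\begin{itemize}
\item the field $K(\eta)$ is $K_2$,
\item $\eta$ is a unit and is not a square in $K_2$,
\item $1+\eta$ is a unit and is a square in $K_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\nu\in\FF_{q^2}$ be a non-square. Every element of $\FF_q$ is a square in $\FF_{q^2}$, so $\nu\neq\pm1$. The element $\overline\eta=4\nu/(1-\nu)^2$ is a non-square, while $1+\overline\eta=(1+\nu)^2/(1-\nu)^2$ is a non-zero square. In particular $\overline\eta\notin\FF_q$, and $\overline\eta$ is a root of an irreducible polynomial $\overline cT^2+\overline bT+1\in\FF_q[T]$. The coefficient $\overline c$ is the inverse of the norm of $\overline\eta$, so it is not a square in $\FF_q$. It remains to lift $\overline b$ and $\overline c$ to $k$ and to apply Hensel's Lemma.
\end{proof}

\subsection{The surface and the two points}
\label{subeq}

We define the following polynomials in $k[t]$:
$$G=(t-1)^2-\pi t,\qquad \ell=(1-\pi t)(\pi^2-\pi t),\qquad F=cG^2+b\pi G+\pi^2.$$
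Let $X\subset\PP^1_k\times\PP^2_k$ be the surface of bidegree $(2,2)$ with equation
\begin{equation}
\label{surface}
G(t)\,(x^2-cy^2)+\pi y(2x-by)=\ell(t)\,z^2,
\end{equation}
and let $g\colon X\to\PP^1_k$ be the first projection. The point $(\pi:0:1)$ lies on the fibres $t=0$ and $t=\infty$. We call $P$ and $Q$, respectively, the two resulting points of $X(k)$.

\begin{ex}
For $k=\QQ$ and $K=\QQ_3$ we may take $\pi=3$, $b=1$ and $c=-1$. Indeed, $T^2-T-1$ is irreducible modulo $3$, the norm of a root $\eta$ is the non-square $-1$, and $1+\eta=\eta^2$. Equation \eqref{surface} becomes equation \eqref{explicit}.
\end{ex}

\begin{lemma}
\label{theta}
Let $\theta\in\overline K$ be a root of $F$. Then $K(\theta)=K^\sharp$ and $v(\theta-1)=1/2$. In particular, $F$ is irreducible over $K$.
\end{lemma}

\begin{proof}
We have $G(\theta)=\pi\eta$ for a root $\eta$ of $cT^2+bT+1$. Hence $K(\theta)$ contains $K_2$, and $\theta-1$ is a root of
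$$T^2-\pi T-\pi(1+\eta).$$
This is an Eisenstein polynomial over $K_2$. Its discriminant is $\pi^2+4\pi(1+\eta)\approx4\pi(1+\eta)$, which is $\pi$ times a square in $K_2$. Therefore $K(\theta)=K_2(\sqrt\pi)$, a field of degree $4=\deg F$ over $K$.
\end{proof}

\begin{prop}
\label{dp}
The surface $X$ is a del Pezzo surface of degree $2$, and $g$ is a conic bundle of class $\alpha=(F,G\ell)$. The zero-cycle $P-Q$ is rationally equivalent to zero over $k$.
\end{prop}

\begin{proof}
Multiplying \eqref{surface} by $G$ gives $(Gx+\pi y)^2-Fy^2=G\ell z^2$, so the generic fibre has class $(F,G\ell)$. The determinant of the quadratic form \eqref{surface} is $F\ell$. This polynomial has degree $6$, and it is separable, because $F$ is irreducible and $\ell$ has the distinct roots $\pi$ and $\pi^{-1}$. It follows that $X$ is smooth and that $g$ is a conic bundle with six degenerate geometric fibres.

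By adjunction, the anticanonical sheaf of $X$ is the pullback of $\mathcal O_{\PP^2}(1)$. We claim that $X\to\PP^2_k$ is finite, necessarily of degree $2$. Since $\ell-\pi^2G=(2\pi^2-\pi)t$, the polynomials $1$, $G$ and $\ell$ are linearly independent. A point of $\PP^2$ with infinite fibre would therefore satisfy
$$x^2-cy^2=y(2x-by)=z=0,$$
which is impossible because $b^2\neq 4c$. This proves the claim, and hence the first statement.

Finally, each of the three factors of
$$G\ell=\bigl((t-1)^2-\pi t\bigr)(1-\pi t)(\pi^2-\pi t)$$
is a norm from $k(t)(\sqrt{\pi t})$, so $(\pi t,G\ell)=0$. The polynomial $G\ell$ is not a square, as $\pi$ is a simple root of it, and the divisor of $\pi t$ is $g(P)-g(Q)$. We conclude by Proposition \ref{rateq}.
\end{proof}

\subsection{The residues over $K$}
\label{subres}

In the rest of this section we regard $\alpha$ as an element of $\Br(K(t))$. We compare it with the simpler class
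$$\beta=(c,\ell)\in\Br(K(t)),$$
whose only non-trivial residues are at $\pi$ and $\pi^{-1}$, where they equal the class of $c$. We put
$$U=\{t\in K\mid v(t)>0\}\subset\PP^1(K).$$

\begin{lemma}
\label{residues}
The following properties hold:
\begin{enumerate}
\item If $\theta$ is a root of $F$, then $\partial_\theta(\alpha)$ is the class of a non-square unit of $K^\sharp$.
\item The classes $\alpha$ and $\beta$ have the same residues at $\pi$ and at $\pi^{-1}$.
\item If $t\in U$ and $t\neq\pi$, then $\alpha(t)=\beta(t)$.
\item If $E/K$ has odd degree and $t$ is a unit of $E$, then $\beta(t)$ is non-zero in $\Br(E)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $G(\theta)=\pi\eta$ and $\theta\approx1$, so $\ell(\theta)\approx-\pi$. The residue is thus the class of $-\pi^2\eta$. The residue field of $K^\sharp$ is $\FF_{q^2}$, in which $-1$ is a square and the reduction of $\eta$ is not.

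(2) and (3) If $t\in U$, then $G(t)\approx 1$ and $F(t)\approx c$. Similarly, $G(\pi^{-1})\approx\pi^{-2}$ and $F(\pi^{-1})\approx c\pi^{-4}$. Both statements follow.

(4) The element $c$ is a non-square unit of $E$, and $v_E(\ell(t))=v_E(\pi)$ is odd. Hence $\ell(t)$ is not a norm from $E_2=E(\sqrt c)$.
\end{proof}

The role of the two degenerate fibres over $\pi$ and $\pi^{-1}$ is to guarantee condition \eqref{away} for $\tau=1$. This is the content of the next lemma.

\begin{lemma}
\label{barrier}
Let $\phi\in K(w)$ be a function that splits $\alpha$, and assume that $\phi(\PP^1(K))$ meets $U$. Then:
\begin{itemize}
\item $\phi$ splits $\beta$,
\item the set $\phi(\PP^1(K))$ contains no unit of $K$,
\item $v_\rho(\phi-1)\leq0$ for all $\rho\in\QQ$.
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{pullback} and Lemma \ref{residues}(2), the residues of $\phi^*\beta$ at the points above $\pi$ and $\pi^{-1}$ agree with those of $\phi^*\alpha=0$. Its other residues are trivial as well, so $\phi^*\beta$ comes from $\Br(K)$. The preimage of $U$ in $\PP^1(K)$ is open and non-empty, hence infinite, so it contains a point $r$ with $\phi(r)\neq\pi$. By Lemma \ref{residues}(3), the value of $\phi^*\beta$ at $r$ is $\beta(\phi(r))=\alpha(\phi(r))=0$. Therefore $\phi^*\beta=0$.

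Lemma \ref{residues}(4) now shows that, if $E/K$ has odd degree and $r\in\PP^1(E)$, then $\phi(r)$ is not a unit of $E$. The case $E=K$ is the second statement.

For the third one, let $\rho=i/j$ with $j$ odd and positive, and assume that $\rho$ is not the valuation of a zero or a pole of $\phi-1$. Take $E=K(\pi^{1/j})$ and $r=(\pi^{1/j})^i$. Since $\phi(r)$ is not a unit, we get
$$v_\rho(\phi-1)=v(\phi(r)-1)\leq0.$$
Such numbers $\rho$ are dense in $\QQ$, so the inequality holds for all $\rho$ by continuity.
\end{proof}

\subsection{Conclusion}
\label{subconc}

\begin{prop}
\label{Usat}
The set $U$ is $\alpha$-saturated.
\end{prop}

\begin{proof}
Suppose that $\phi$ splits $\alpha$ and that $\phi(\PP^1(K))$ meets both $U$ and its complement. These two sets are open, so their preimages in $\PP^1(K)$ are infinite. After composing $\phi$ with an automorphism of the source, we may assume that
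$$t_0=\phi(0)\in U\qquad\text{and}\qquad t_1=\phi(\infty)\notin U\cup\{\pi^{-1},\infty\}.$$
By Lemma \ref{barrier}, we have $v(t_1)<0$ and $\beta(t_1)=0$.

Lemmas \ref{theta}, \ref{residues}(1) and \ref{barrier} show that Proposition \ref{parity} applies with $L=K$ and $\tau=1$. We obtain
\begin{equation}
\label{first}
v(A_0-B_0)\equiv v(A_n-B_n)\pmod2.
\end{equation}

Next, consider the polynomial $B-\pi A$. It has degree $n$ and non-zero constant term, and its roots are the points above $\pi^{-1}$. If $r$ is a root of odd multiplicity, then $c$ is a square in $K(r)$ by \eqref{pullback}. Hence $f(K(r)/K)$ is even, and the norm of $r$ has even valuation. It follows that the product of all the roots has even valuation, that is
\begin{equation}
\label{second}
v(B_0-\pi A_0)\equiv v(B_n-\pi A_n)\pmod2.
\end{equation}

Put $\delta(t)=v(t-1)-v(1-\pi t)$. Subtracting \eqref{second} from \eqref{first} gives $\delta(t_0)\equiv\delta(t_1)\pmod 2$. Since $v(t_0)>0$, we have $\delta(t_0)=0$. On the other hand, $\beta(t_1)=0$ means that
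$$v(\ell(t_1))=v(1-\pi t_1)+1+v(t_1)$$
is even. Thus $\delta(t_1)=v(t_1)-v(1-\pi t_1)$ is odd, a contradiction.
\end{proof}

We have $g(P)=0\in U$ and $g(Q)=\infty\notin U$. By Lemma \ref{saturated}, the points $P$ and $Q$ are not $R$-equivalent over $K$, and a fortiori not over $k$. By Proposition \ref{dp} they are rationally equivalent over $k$, so they have the same image in $\Hh^1(k,S)$. This proves Theorem \ref{thm1}.

We record a consequence for the torsor itself.

\begin{cor}
Let $Y\to X$ be the universal torsor with trivial fibre over $P$. Then every smooth projective compactification of $Y$ has two $k$-points that are not $R$-equivalent over $K$. In particular, $Y$ is not stably rational over $K$.
\end{cor}

\begin{proof}
The set of $R$-equivalence classes is a stable birational invariant of smooth projective varieties, compatibly with field extensions (see \cite[Proposition 10]{tores}). We may therefore use a compactification to which the morphism $Y\to X$ extends. Since $\ev(P)=\ev(Q)=0$, there are $k$-points of $Y$ above $P$ and above $Q$. An $R$-equivalence between them would project to one between $P$ and $Q$.
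\end{proof}

\section{Construction of conic bundles with more degenerate fibres}
\label{seccb}

We turn to Theorems \ref{thm2} and \ref{thm3}. This time we apply Proposition \ref{parity} to a point $\tau$ that is not $K$-rational, for which condition \eqref{away} is automatic. We first state the resulting criterion, and then we give the two constructions.

We keep the constants $\pi$, $b$ and $c$ of Section \ref{secdp}, and we put
$$\tau=\sqrt\pi,\qquad L=K(\tau).$$
The field $L^\sharp=K(\sqrt c,\sqrt\tau)$ has degree $8$ over $K$, and its residue field is $\FF_{q^2}$.

\begin{prop}
\label{wall}
Let $\alpha\in\Br(K(t))$ be a quaternion class, and let $j\in\ZZ$. Suppose that there exists $\theta\in\overline K$ such that:
\begin{itemize}
\item the field $K(\theta)$ is $L^\sharp$ and $\theta\approx\pi^j\tau$,
\item the residue $\partial_\theta(\alpha)$ is the class of a non-square unit.
\end{itemize}
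Then the set $U_j=\{t\in K\mid v(t)>j\}$ is $\alpha$-saturated.
\end{prop}

\begin{proof}
Put $\tau_j=\pi^j\tau$, and let $\phi$ be a function that splits $\alpha$. Any two distinct points of $\PP^1(K)$ can be moved to $0$ and $\infty$, so it suffices to show that $\phi(0)\in U_j$ if and only if $\phi(\infty)\in U_j$.

The elements $\tau_j$ and $-\tau_j$ are conjugate over $K$, hence $v_\rho(\phi-\tau_j)=v_\rho(\phi+\tau_j)$ for all $\rho$. The difference of these two functions is $2\tau_j$, so
$$v_\rho(\phi-\tau_j)\leq v(2\tau_j)=v(\tau_j)<v(\theta-\tau_j).$$
Since $\tau_j\notin K$, Proposition \ref{parity} applies and gives
$$v_L(A_0-\tau_jB_0)\equiv v_L(A_n-\tau_jB_n)\pmod 2.$$
Now $v_L$ is even on $K^*$ and odd on $\tau_jK^*$. Thus, for a non-zero pair $(x,y)\in K^2$, the integer $v_L(x-\tau_jy)$ is odd if and only if $v(x)>v(\tau_jy)$, that is, if and only if $(x:y)\in U_j$. The claim follows.
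\end{proof}

\begin{rem}
No assumption is made on the other residues of $\alpha$. We use this freedom in the next subsection to impose many rational equivalences at once.
\end{rem}

\subsection{Arbitrarily large fibres}

Fix $m\geq2$. The field $k(\sqrt c,\sqrt\tau)$ has degree $8$ over $k$. We choose a primitive element $\theta$ of it with $\theta\approx\tau$. For instance, if $\gamma$ is any primitive element, then $\tau+\pi^N\gamma$ will do for all large $N$. For $1\leq j\leq m-1$ and $1\leq i\leq m$, we put
$$\theta_j=\pi^j\theta,\qquad t_i=\pi^i.$$
We have $K(\theta_j)=L^\sharp$, so the minimal polynomial $F_j$ of $\theta_j$ over $k$ remains irreducible over $K$. The polynomials $F_j$ are distinct, because $v(\theta_j)=j+1/2$. Let $F$ now denote their product.

\begin{lemma}
\label{normh}
There exists a polynomial $h\in k[t]$ such that:
\begin{itemize}
\item $h(t_i)=1$ and $(t-t_i,h)=0$ in $\Br(k(t))$, for all $i$,
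\item the class of $h(\theta_j)$ modulo the squares of $L^\sharp$ is that of a non-square unit, for all $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the $k[t]$-algebra
$$\mathcal A=k[t,s_1,\dots,s_m]/\bigl(s_1^2-(t-t_1),\dots,s_m^2-(t-t_m)\bigr),$$
which is free of rank $2^m$. We look for $h$ of the form $N_{\mathcal A/k[t]}(u)$ with $u\in\mathcal A$. By transitivity of norms, such an $h$ is a norm from $k[t][\sqrt{t-t_i}]$ for every $i$. Hence $(t-t_i,h)=0$, provided that $h\neq0$.

Since $v(\pi^j\tau-t_i)\leq j+1/2$, we have $\theta_j-t_i\approx\pi^j\tau-t_i$. The right-hand side lies in $L^*$, so it is a square in $L^\sharp$. Therefore $\theta_j-t_i$ is a square in $L^\sharp$ for all $i$, and there is an isomorphism of $L^\sharp$-algebras
$$(\mathcal A/F_j\mathcal A)\otimes_kK\simeq(L^\sharp)^{2^m}.$$
In this algebra, the elements whose norm lies in the square class of a non-square unit form a non-empty open set. As $k$ is dense in $K$, this set contains an element $u_j$ of $\mathcal A/F_j\mathcal A$.

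By the Chinese Remainder Theorem, there is $u\in\mathcal A$ congruent to $u_j$ modulo $F_j$ for all $j$, and to $1$ modulo $t-t_i$ for all $i$. Its norm has the required properties.
\end{proof}

Let $g\colon X\to\PP^1_k$ be a standard conic bundle of class $\alpha=(F,h)$. Since $F(t_i)\neq0$ and $h(t_i)=1$, the fibre over $t_i$ contains a $k$-point $P_i$. The polynomial $h$ is not a square, so Proposition \ref{rateq}, applied to $\psi=(t-t_i)/(t-t_{i'})$, shows that $P_1,\dots,P_m$ are pairwise rationally equivalent over $k$.

Over $K$, the residue of $\alpha$ at $\theta_j$ is the class of $h(\theta_j)$. By Proposition \ref{wall}, the sets $U_1,\dots,U_{m-1}$ are $\alpha$-saturated. If $i<i'$, then $U_i$ contains $t_{i'}$ but not $t_i$. Hence $P_i$ and $P_{i'}$ are not $R$-equivalent over $K$, by Lemma \ref{saturated}. This proves Theorem \ref{thm2}.

\subsection{A surface with constant Brauer group}

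In this subsection $k=K$. We construct a class to which Proposition \ref{wall} applies and which has only one non-trivial residue. Consider the following polynomials in $L[t]$:
$$G_+=(t-\tau)^2-\tau^3,\qquad F_+=cG_+^2+b\tau^3G_++\tau^6.$$
Let $G_-$ and $F_-$ be their conjugates over $K$, obtained by replacing $\tau$ with $-\tau$. We now set
$$h=G_+G_-\in K[t],\qquad F=cF_+F_-\in K[t],\qquad\alpha=(F,h).$$
For $t\in\overline K$ with $v(t+\tau)\leq1/2$, the definitions give
\begin{equation}
\label{far}
G_-(t)\approx(t+\tau)^2\qquad\text{and}\qquad F_-(t)\approx c\,(t+\tau)^4,
\end{equation}
and the conjugate relations hold if $v(t-\tau)\leq 1/2$.

\begin{lemma}
\label{single}
The polynomial $F$ is irreducible, and the closed point that it defines is the only one at which $\alpha$ has non-trivial residue. Any root $\theta$ of $F_+$ satisfies the hypotheses of Proposition \ref{wall} with $j=0$.
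\end{lemma}

\begin{proof}
Let $\theta$ be a root of $F_+$. Then $G_+(\theta)=\tau^3\eta$ with $\eta$ as in Lemma \ref{constants}, and therefore
$$(\theta-\tau)^2=\tau^3(1+\eta).$$
In particular $v(\theta-\tau)=3/4$, so $\theta\approx\tau$ and $v(\theta+\tau)=1/2$. By Krasner's Lemma, $K(\theta)$ contains $\tau$, and hence also $\eta$. Since $1+\eta$ is a square in $K_2$, we get $K(\theta)=L_2(\sqrt\tau)=L^\sharp$. This field has degree $8$ over $K$, so $F$ is irreducible. By \eqref{far},
$$h(\theta)\approx\tau^3\eta\,(\theta+\tau)^2.$$
As $\tau$ is a square in $L^\sharp$, the residue $\partial_\theta(\alpha)$ is the class of the non-square unit $\eta$.

The degrees of $F$ and $h$ are even, so only the roots of $h$ remain to be examined. Up to conjugation, it suffices to consider a root $r$ of $G_+$. We have $v(r-\tau)=3/4$, so again $\tau\in K(r)$ and \eqref{far} applies. It shows that $r$ is a simple root of $h$ and that
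$$F(r)=c\,\tau^6F_-(r)\approx c^2\tau^6(r+\tau)^4.$$
This is a square in $K(r)$, so the residue at $r$ is trivial.
\end{proof}

Let $g\colon X\to\PP^1_K$ be a standard conic bundle of class $\alpha$. By Lemma \ref{single}, it has eight degenerate geometric fibres.

\begin{prop}
\label{vanishing}
The groups $\Br(X)/\Br(K)$, $\Hh^1(K,S)$ and $A_0(X)$ are trivial.
\end{prop}

\begin{proof}
The Brauer group of a smooth conic is a quotient of the Brauer group of its base field. Hence every element of $\Br(X)$ is the pullback of a class $\gamma\in\Br(K(t))$. The fibres of $g$ are reduced, so the residue of $\gamma$ at a closed point is killed by the function field of the corresponding fibre. It is therefore trivial if the fibre is smooth. At $\theta$, it is either trivial or equal to $\partial_\theta(\alpha)$. Thus one of $\gamma$ and $\gamma-\alpha$ has no residues, and comes from $\Br(K)$. Since the pullback of $\alpha$ is zero, we get $\Br(X)/\Br(K)=0$.

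As $\Hh^3(K,\mathbb G_m)=0$, the Hochschild--Serre spectral sequence now gives $\Hh^1(K,\Pic(\overline X))=0$. By Tate--Nakayama duality, this group is dual to $\Hh^1(K,S)$ (see \cite[Chapter I, Corollary 2.3]{Milne}), so $\Hh^1(K,S)=0$. Finally, $A_0(X)=0$, because $\Phi$ is injective for geometrically rational surfaces over $p$-adic fields by \cite{H90}.
\end{proof}

It remains to exhibit two classes. For $t\in K$ we have $v(t\pm\tau)\leq1/2$, so \eqref{far} gives $h(t)\approx(t^2-\pi)^2$. Hence $h(t)$ is a square, and the fibre over $t$ has a $K$-point. By Lemma \ref{single} and Proposition \ref{wall}, the set $U_0$ is $\alpha$-saturated. It contains $0$ but not $1$, so by Lemma \ref{saturated} the $K$-points above $0$ are not $R$-equivalent to those above $1$. Together with Proposition \ref{vanishing}, this proves Theorem \ref{thm3}.

\end{document}
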